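\documentclass[12pt]{article}
\usepackage[a4paper,textwidth=450pt,textheight=675pt]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}
\title{Every Projective Scheme is a Moduli Space of Sheaves on One Toric Fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a single nonsingular projective toric fourfold $X$ over $\ZZ$ such that every projective scheme over $\ZZ$ is isomorphic to the moduli space of all Gieseker semistable sheaves on $X$ with a suitable Chern character and polarisation. There are no extra components, smooth factors or nilpotents. The fourfold is the square of a toric surface, the sheaves are $\mu$-stable equivariant vector bundles, and each of these moduli spaces equals its own torus fixed point locus. The Chern characters lie in one arithmetic progression $v_0+lv_1$, and the equations of the moduli space are read off from the binary digits of $6l$. Similarly, every quasi-projective scheme over $\ZZ$ is a moduli space of $\mu$-stable vector bundles on $X$. As an application, we obtain Chern characters which belong to semistable sheaves in only one characteristic, and we show that computing Euler characteristics of moduli spaces of sheaves on $X$ is $\#\mathrm{P}$-hard.
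\end{abstract}

\section{Introduction}

By Vakil's Murphy's Law \cite{Vak}, every singularity of finite type over $\ZZ$ occurs, up to a smooth factor, on some moduli space of stable sheaves. This is a local statement, and the underlying variety changes with the singularity. It leaves room for a structure theory of the moduli spaces on a given variety $X$, especially when $X$ is toric. Indeed, building on Klyachko's description of equivariant vector bundles \cite{Kly}, Kool expresses the torus fixed point loci of these moduli spaces as quotients of spaces of configurations of linear subspaces \cite{Koo1}. On toric surfaces, the moduli spaces of stable torsion free sheaves are smooth and his description gives generating functions for their Euler characteristics \cite{Koo2}. On $\PP^2$, the theorem of Dr\'ezet and Le Potier tells us exactly when they are nonempty \cite{DLP}. This paper asks which schemes occur as moduli spaces, and as fixed point loci, on a fixed toric variety of higher dimension.

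Several universality results are known. Payne proved Murphy's Law for moduli of equivariant vector bundles on varying toric varieties \cite{Pay}, and N{\o}dland showed that the varieties can be taken nonsingular and projective \cite{Nod}. Schmiermann proved it for the fixed point loci of Quot schemes of points on $\mathbb{A}^4$ \cite{Sch}. These results are local. Global results exist for quivers. Every projective variety is a moduli space of representations of a quiver with relations \cite{Hil} and a quiver Grassmannian \cite{Rei}, even for a fixed wild quiver \cite{Rin}. There the equations of the variety are part of the input, either as relations or as an ambient representation. For sheaves on a fixed $X$, the only input is a bounded number of integers, namely the Chern character and the polarisation.

We show that this input suffices. For a nonsingular projective toric variety $X$ over $\ZZ$ with torus $T$, an ample $\QQ$-divisor $H$ and a class $v\in A^*(X)_\QQ$, denote by $\cM^{ss}_H(v)\supset\cM^s_H(v)$ the moduli spaces over $\ZZ$ of Gieseker semistable and stable sheaves with Chern character $v$. Denote by $\mathcal{N}_H(v)$ the open subscheme of $\mu$-stable vector bundles.

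\begin{theorem}[Theorem \ref{main}]\label{intro}
There exist a nonsingular projective toric surface $S$ over $\ZZ$, classes $v_0,v_1\in A^*(X)_\QQ$ on $X=S\times S$, and ample $\QQ$-divisors $H_\epsilon$ depending polynomially on a small rational number $\epsilon>0$, with the following properties.
\begin{enumerate}
\item[$\mathrm{(i)}$] For every projective scheme $Y$ over $\ZZ$ there is an integer $l>0$ such that, for all sufficiently small $\epsilon$,
\[
Y\cong\cM^{ss}_{H_\epsilon}(v_0+lv_1)=\cM^{s}_{H_\epsilon}(v_0+lv_1)=\cM^{s}_{H_\epsilon}(v_0+lv_1)^T .
\]
\item[$\mathrm{(ii)}$] For every quasi-projective scheme $Y$ over $\ZZ$ there is an integer $l>0$ such that $Y\cong\mathcal{N}_{H_\epsilon}(v_0+lv_1)$ for all sufficiently small $\epsilon$.
\end{enumerate}
These moduli spaces are fine and parametrise $\mu$-stable equivariant vector bundles.
\end{theorem}

\noindent Since Gieseker moduli spaces are projective over $\ZZ$ \cite{Lan}, the theorem determines exactly which schemes are moduli spaces on $X$. It controls the entire moduli space, so it also applies to global invariants and to the question of nonemptiness (Examples \ref{exchar} and \ref{exhard}).

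We mention the limits of the result. How small $\epsilon$ has to be depends on $Y$, and we do not know whether one polarisation would do. The Picard rank of $X$ is large, and we prove nothing about projective spaces. No toric surface has the property of the theorem for torsion free stable sheaves, by smoothness, and we leave toric threefolds open.

The proof has two independent parts. In section 2, we single out Chern characters on $S\times S$ for which the reflexive hull of \emph{every} semistable sheaf comes from a configuration of linear subspaces (Theorem \ref{class}). The argument uses only the four rulings of $S\times S$ and works in all characteristics. In section 3, we construct one finite pattern of inclusions of subspaces whose moduli space can be any projective scheme, depending only on the dimensions of the subspaces (Theorem \ref{univ}). Stability forces a few of the subspaces to describe the polynomials of degree at most $n$, together with multiplication by $t$. The inclusions then force further subspaces to compute the binary digits of $n$ and to impose them as equations. The two parts are combined in section 4.

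Encoding linear maps by subspaces is von Staudt's classical method; see \cite{KPY} for a noncommutative version. The use of bilinear equations in the last step follows \cite{Hil}, \cite{Rei}. The idea of feeding an unbounded amount of data into a problem of fixed size through a numerical parameter appears in a different setting in \cite{FMS}.

\section{Semistable Sheaves on Products of Toric Surfaces}

In this section, we attach equivariant vector bundles to configurations of subspaces and classify all semistable sheaves with the same Chern character. We then treat families and stability. Throughout, $k$ is an algebraically closed field of any characteristic and $B$ is a noetherian scheme. A subbundle is a subsheaf with locally free quotient.

Fix an integer $s\geq1$. Blow up torus fixed points of $\PP^1\times\PP^1$ repeatedly, over $\ZZ$, until we reach a surface $S_0$ with at least $s$ fixed points. Let $S$ be the blow-up of $S_0$ in $s$ of them, with disjoint exceptional curves $C_1,\ldots,C_s$. Denote by $\alpha,\beta$ the classes of the two rulings and put $A=\alpha+\beta$. Denote by $e_a$ the total transforms of all exceptional curves, numbered such that $e_i=C_i$ for $i\leq s$. They satisfy $e_a^2=-1$ and are orthogonal to each other and to $\alpha,\beta$. Let $S^\circ\subset S$ be the complement of the exceptional locus of $S\to\PP^1\times\PP^1$.

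Let $X=S\times S$. For a divisor $\gamma$ on $S$, we write $\gamma$ and $\gamma'$ for its pull-backs from the first and the second factor.

\begin{definition}
A \emph{type} is a collection of integers $q=(r;q_i,q'_j,q_{ij})_{1\leq i,j\leq s}$ with $r>0$. A \emph{configuration of type $q$} over $B$ is a vector bundle $\cV$ of rank $r$ on $B$ with subbundles $\cV_i,\cV'_j$ such that $\cV/\cV_i$, $\cV/\cV'_j$ and $\cV/(\cV_i+\cV'_j)$ are locally free of ranks $q_i$, $q'_j$ and $q_{ij}$. \hfill$\oslash$
\end{definition}

\noindent Any subbundles $\cV_i,\cV'_j\subset\cV$ define a sheaf $\cE(\cV)$ on $X\times B$ by the exact sequence
\begin{multline}\label{res}
0\to\cE(\cV)\to\cO_X\boxtimes\cV\to\bigoplus_i\cO_{C_i}\boxtimes\cV/\cV_i\ \oplus\ \bigoplus_j\cO_{C'_j}\boxtimes\cV/\cV'_j\\
\to\bigoplus_{i,j}\cO_{C_i\cap C'_j}\boxtimes\cV/(\cV_i+\cV'_j)\to0 .
\end{multline}
This sheaf is $T$-equivariant. Over a field it is locally free, because a point of $X$ lies on at most one $C_i$ and one $C'_j$, and any two subspaces admit a common adapted basis. For a configuration of type $q$, all terms of \eqref{res} are flat over $B$. Hence $\cE(\cV)$ is a vector bundle whose formation commutes with base change. Its fibres have Chern character
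\[
v(q)=r-\sum_iq_i\,\ch(\cO_{C_i})-\sum_jq'_j\,\ch(\cO_{C'_j})+\sum_{i,j}q_{ij}\,\ch(\cO_{C_i\cap C'_j}).
\]

\subsection{Vector Bundles on Ruled Surfaces}

In this subsection and the next, we work over $k$. Put $g(\tau)=\max(\tau,\tau^2)$.

\begin{proposition}\label{ineq}
Let $\Sigma$ be either $S$, ruled by the class $\beta$, or a product $\PP^1\times\Gamma$, ruled over a nonsingular projective curve $\Gamma$. Let $\cG$ be a vector bundle of rank $r$ on $\Sigma$ which is trivial on the general fibre. Put $\tau_a=c_1(\cG)\cdot e_a/r$. Then
\[
\ch_2(\cG)\leq-\frac r2\sum_ag(\tau_a),
\]
where the sum is empty for $\PP^1\times\Gamma$.
\end{proposition}
\begin{proof}
In the second case, let $\alpha$ be the pull-back of $\cO_{\PP^1}(1)$ and $\beta$ a fibre. Let $L=-\alpha+c\beta+\sum\eta_ae_a$ for integers $c,\eta_a$. The bundle $\cG(L)$ has no cohomology on the general fibre. So its direct image vanishes and its first higher direct image is torsion, which gives $H^0(\cG(L))=H^2(\cG(L))=0$. Riemann--Roch now reads
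\begin{equation}\label{RR}
-h^1(\cG(L))=\ch_2(\cG)+\frac r2\sum_a\big((2\eta_a-1)\tau_a-\eta_a(\eta_a-1)\big).
\end{equation}
The $a$th summand equals $\tau_a^2-(\tau_a-\eta_a)(\tau_a-\eta_a+1)$. It is $\tau_a$ for $\eta_a=1$ and at least $\tau_a^2$ for $\eta_a=\lceil\tau_a\rceil$.
\end{proof}

\begin{proposition}\label{surf}
Let $\cG$ be a vector bundle of rank $r$ on $S$ which is trivial on the general fibres of both rulings. Assume $c_1(\cG)=-\sum q_iC_i$ and $\ch_2(\cG)\geq-\frac12\sum q_i$. Then $V=H^0(\cG^\vee)^\vee$ has dimension $r$, and there are subspaces $V_i$ of codimension $q_i$ such that
\[
\cG=\ker\Big(V\otimes\cO_S\to\bigoplus_i(V/V_i)\otimes\cO_{C_i}\Big).
\]
Likewise, a vector bundle on $\PP^1\times\PP^1$ with $\ch_2\geq0$ which is trivial on the general fibres of both rulings is trivial.
\end{proposition}
\begin{proof}
Apply \eqref{RR} to $\cG^\vee$ with all $\eta_a=0$. The right hand side is $\ch_2(\cG)+\frac12\sum q_i\geq0$, so it vanishes. Using both rulings, we find that $\cG^\vee(-\alpha)$, $\cG^\vee(-\beta)$ and $\cG^\vee(-\alpha-\beta)$ have no cohomology. A point $x\in S^\circ$ is the complete intersection of two fibres, and its Koszul resolution shows that $H^0(\cG^\vee)\to\cG^\vee|_x$ is an isomorphism. The same argument proves the last assertion.

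We obtain an inclusion $\cG\subset V\otimes\cO_S$ which is an equality over $S^\circ$. Its cokernel $\cQ$ has no zero-dimensional subsheaves and satisfies $c_1(\cQ)=\sum q_iC_i$ and $\chi(\cQ)=\sum q_i$. The components of the exceptional locus have linearly independent classes, so $\cQ=\bigoplus\cQ_i$ with $\cQ_i$ supported on $C_i$ with multiplicity $q_i$. Let $I$ be the ideal of $C_i$. The sheaf $I^j\cQ_i/I^{j+1}\cQ_i$ is a quotient of $V\otimes\cO_{\PP^1}(j)$, so its Euler characteristic is at least $j+1$ times its rank. Since $\chi(\cQ)=\sum q_i$, these sheaves vanish for $j>0$, and $\cQ_i$ is a quotient of $V\otimes\cO_{C_i}$ whose Euler characteristic equals its rank. Hence $\cQ_i=(V/V_i)\otimes\cO_{C_i}$.
\end{proof}

\subsection{Classification of Semistable Sheaves}

Let $H_1=A-\sum\epsilon_ae_a$ and $H_2=A-\sum\epsilon'_ae_a$ be ample $\QQ$-divisors on $S$, so that all $\epsilon_a,\epsilon'_a$ are positive. Let $H=H_1+H'_2$ and $\kappa=H_1^2/H_2^2$. After division by $3H_2^2$, the degree of a divisor on $X$ with respect to $H$ is
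\[
\deg(\gamma_1+\gamma_2')=\gamma_1\cdot H_1+\kappa\,\gamma_2\cdot H_2 .
\]
We use this normalisation for all slopes.

\begin{theorem}\label{class}
Assume $\sum\epsilon_a\leq\frac12$ and $\sum\epsilon'_a\leq\frac12$. Let $q$ be a type and let $\cE$ be a $\mu$-semistable torsion free sheaf on $X$ with $\ch(\cE)=v(q)$. Then $\cE^{\vee\vee}\cong\cE(V)$ for a configuration $V$ of some type $(r;q_i,q'_j,\tilde q_{ij})$ with $\tilde q_{ij}\geq q_{ij}$ for all $i,j$.
\end{theorem}
\begin{proof}
The sheaf $\cF=\cE^{\vee\vee}$ is $\mu$-semistable, and
\[
\ch_2(\cF)=\tfrac12\sum q_iC_i^2+\tfrac12\sum q'_jC_j'^{\,2}+\sum q_{ij}C_iC'_j+[Z]
\]
for an effective cycle $Z$ of codimension two. Put $|q|=\sum q_i$. The cycle $Z$ meets products of nef divisors nonnegatively. Therefore
\begin{equation}\label{lower}
\ch_2(\cF)\cdot[S\times\mathrm{pt}]\geq-\tfrac12|q|,\qquad\ch_2(\cF)\cdot\gamma_1\gamma'_2\geq0,
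\end{equation}
whenever $\gamma_1,\gamma_2$ are nef and one of them is $\alpha$, $\beta$ or $A$. Recall that reflexive sheaves on $X$ are locally free outside codimension three and are determined by their restrictions to the complement of a subset of codimension two \cite[Sect.~1]{Har}.

\medskip\noindent\emph{Step 1: $\cF$ is trivial on the general fibre of each of the four rulings of $X$.} By symmetry, it suffices to consider the ruling $X\to\PP^1\times S$ given by $\beta$. On the generic fibre, $\cF$ splits as $\bigoplus\cO(a_j)^{\oplus r_j}$ with $a_1>a_2>\cdots$. The Harder--Narasimhan filtration of this bundle extends to a filtration of $\cF$ by saturated subsheaves. Let $\cG_j$ be the reflexive hulls of its graded pieces. Write
\[
c_1(\cG_j)/r_j=a_j\alpha+b_j\beta-\sum_a\tau_{ja}e_a+\xi'_j,
\]
so that $\cG_j$ has slope $\mu_j=a_j+b_j-\sum_a\epsilon_a\tau_{ja}+\kappa\,\xi_j\cdot H_2$. From $c_1(\cF)$ we get $\sum r_ja_j=0$ and $\sum_{j,a}r_j\tau_{ja}=|q|$. The partial sums of $\sum r_j(\mu_j-\mu(\cF))$ are nonpositive by semistability, and the $a_j$ decrease. Summation by parts gives
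\begin{equation}\label{abel}
\sum_jr_ja_j\mu_j\leq\mu(\cF)\sum_jr_ja_j=0 .
\end{equation}

Consider the class $\Theta=[S\times\mathrm{pt}]+\kappa\beta H'_2$. We apply Proposition \ref{ineq} to $\cG_j(-a_j\alpha)$ on two surfaces: a general $S\times\{y\}$, and the product of a general fibre of class $\beta$ with a general curve in a very ample multiple of $H_2$. The sheaf is locally free along both. Since $\alpha^2=0$, we obtain
\begin{align*}
\frac{\ch_2(\cG_j)\cdot\Theta}{r_j}&\leq a_j(b_j+\kappa\,\xi_j\cdot H_2)-\frac12\sum_ag(\tau_{ja})\\
&=a_j\mu_j-a_j^2+a_j\sum_a\epsilon_a\tau_{ja}-\frac12\sum_ag(\tau_{ja}).
\end{align*}
On the other hand, $-\frac12|q|\leq\ch_2(\cF)\cdot\Theta\leq\sum\ch_2(\cG_j)\cdot\Theta$. Together with \eqref{abel}, this gives
\[
\sum_jr_j\Big[a_j^2-a_j\sum_a\epsilon_a\tau_{ja}+\frac12\sum_a\big(g(\tau_{ja})-\tau_{ja}\big)\Big]\leq0 .
\]
The bracket is nonnegative if $a_j=0$. In general, $\tau^2\leq1+2(g(\tau)-\tau)$ implies $|a_j\tau|\leq\frac12(a_j^2+1)+g(\tau)-\tau$. As $\sum\epsilon_a\leq\frac12$, the bracket is at least $a_j^2-\frac14(a_j^2+1)$, which is positive for a nonzero integer $a_j$. Hence all $a_j$ vanish.

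\medskip\noindent\emph{Step 2: there is an inclusion $\cF\subset V\otimes\cO_X$ which is an equality over $S^\circ\times S^\circ$.} By Step 1, \eqref{lower} and symmetry, Proposition \ref{surf} applies to $\cF$ on a general $S\times\{y\}$, on a general $\{x\}\times S$, and on the product of two general fibres, one in each factor. Let $\cF_0$ be the reflexive extension of $\cF|_{S^\circ\times S^\circ}$ to $(\PP^1)^4$. On a general coordinate surface $\PP^1\times\PP^1$ in each of the six directions, $\cF_0$ is locally free and trivial outside a finite set, hence trivial.

We claim that a reflexive sheaf $\cF_0$ on $(\PP^1)^n$, $n\geq2$, which is trivial on general coordinate surfaces in all directions is trivial. For $n=2$ there is nothing to prove. For $n>2$, let $\pi$ forget the first coordinate. The sheaf $\pi^*\pi_*\cF_0$ is reflexive \cite[Sect.~1]{Har}. By cohomology and base change, $\pi^*\pi_*\cF_0\to\cF_0$ is an isomorphism along each fibre of $\pi$ along which $\cF_0$ is locally free and trivial. The zero divisor of its determinant therefore misses a general coordinate surface in direction $(1,i)$ for every $i$. So this divisor is zero and $\cF_0\cong\pi^*\pi_*\cF_0$. The sheaf $\pi_*\cF_0$ inherits the hypothesis, and the claim follows by induction.

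Thus $\cF=V\otimes\cO$ over $S^\circ\times S^\circ$. For general $y$, Proposition \ref{surf} shows that every section of $\cF^\vee$ on $S^\circ\times\{y\}$ extends to $S\times\{y\}$. The same holds for the other factor. So the elements of $V^\vee$, viewed as rational sections of $\cF^\vee$, have no poles. They give the required inclusion.

\medskip\noindent\emph{Step 3: $\cF$ comes from a configuration.} On a general $S\times\{y\}$, the cokernel of the inclusion is $\bigoplus(V/V_i(y))\otimes\cO_{C_i}$. So the cokernel defines rational maps from $C_i\times S$ to Grassmannians of $V$, and these factor through rational maps $\psi_i\colon y\mapsto V_i(y)$. Let $S^1\subset S^\circ$ be the open set on which all $\psi_i$ are regular. Its complement in $\PP^1\times\PP^1$ is finite. Let $\cW_i$ be the pull-back of the universal quotient bundle along $\psi_i$. Over $S\times S^1$ we have
\[
\cF=\ker\Big(V\otimes\cO\to\bigoplus_i\cO_{C_i}\boxtimes\cW_i\Big),
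\]
since both sides are reflexive and they agree in codimension one. A general curve $\Gamma\in|A|$ lies in $S^1$. By \eqref{lower},
\[
0\leq\ch_2(\cF)\cdot H_1A'=-\sum_i(C_i\cdot H_1)\deg(\cW_i|_\Gamma).
\]
Hence each $\psi_i$ is constant on $\Gamma$. Two such curves meet, so $\psi_i$ is constant, with value $V_i$ say. The other factor gives subspaces $V'_j$. The reflexive subsheaves $\cF$ and $\cE(V)$ of $V\otimes\cO_X$ agree in codimension one, so they are equal.

\medskip\noindent\emph{Step 4: the inequalities.} We now have $[Z]=\sum(\tilde q_{ij}-q_{ij})C_iC'_j$. The divisor $L_i=H_1+\sum_{h\neq i}(H_1\cdot C_h)C_h$ is nef, positive on $C_i$ and zero on the other $C_h$. So $[Z]\cdot L_iL'_j\geq0$ gives $\tilde q_{ij}\geq q_{ij}$.
\end{proof}

\subsection{Families}

\begin{proposition}\label{fam}
The functor $\cV\mapsto\cE(\cV)$ is an equivalence from the groupoid of configurations of type $q$ over $B$ to the groupoid of vector bundles on $X\times B$ all of whose geometric fibres come from configurations of type $q$.
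\end{proposition}
\begin{proof}
Over $k$, all groups $\mathrm{Ext}^*_S(\cO_{C_i},\cO_S)$ vanish. So \eqref{res} and the K\"unneth formula show that $\cE(V)^\vee$ has space of sections $V^\vee$ and no higher cohomology. Let $\cE$ be a vector bundle as in the statement and let $\cV$ be the dual of the direct image of $\cE^\vee$ on $B$. Then $\cV$ is locally free of rank $r$, and the canonical map $\cE\to\cO_X\boxtimes\cV$ restricts to the inclusion in \eqref{res} on each geometric fibre. So it is injective, with cokernel $\cQ$ flat over $B$.

Regard the restriction of $\cQ$ to $S\times(S^\circ\times B)$ as a family of sheaves on $S$. It is flat, since the map is injective on each fibre $S$. It splits as $\bigoplus\cQ_i$, where $\cQ_i$ has fibres $\cO_{C_i}^{\oplus q_i}$. The direct image $\cW_i$ of $\cQ_i$ on $S^\circ\times B$ is a locally free quotient of $\cV$ of rank $q_i$. The kernel of the surjection $\cO_S\boxtimes\cW_i\to\cQ_i$ is flat with fibres $\cO_S(-C_i)^{\oplus q_i}$. As $\cO_S$ has no higher cohomology, this kernel has the form $\cO_S(-C_i)\boxtimes\cW$. Since $h^0(\cO_S(C_i))=1$, its inclusion is given by a map $\cW\to\cW_i$, which is invertible on each fibre. Hence $\cQ_i=\cO_{C_i}\boxtimes\cW_i$.

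The morphism from $S^\circ\times B$ to the Grassmannian of $\cV$ defined by $\cW_i$ is constant on the geometric fibres over $B$. Locally on $B$, it therefore maps to an affine chart. All functions on $S^\circ\times B$ come from $B$, so the morphism factors through $B$. This gives subbundles $\cV_i\subset\cV$, and by symmetry $\cV'_j\subset\cV$.

The subsheaves $\cE$ and $\cE(\cV)$ of $\cO_X\boxtimes\cV$ agree over $\Omega=(S\times S^\circ\cup S^\circ\times S)\times B$. Each of them is the direct image of its restriction to $\Omega$. For $\cE$ and for $\cO_X\boxtimes\cV$ this holds because the complement of $\Omega$ has codimension two in every fibre. For $\cE(\cV)$ it then follows because $\Omega$ is fibrewise dense in each $C_i$ and $C'_j$. So $\cE=\cE(\cV)$.

Finally, the map from $\cQ$ to the third term of \eqref{res} is injective on geometric fibres, so its cokernel is flat over $B$. This says that $\cV/(\cV_i+\cV'_j)$ is locally free, necessarily of rank $q_{ij}$. The construction is functorial and recovers $\cV$ from $\cE(\cV)$.
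\end{proof}

\subsection{Matching Stability}

\begin{definition}\label{stab}
Let $V$ be a vector space with a finite list of subspaces, each of which is assigned a \emph{level} in $\{1,2,3,4\}$. For a subspace $W\subset V$, put
\[
\theta_\nu(W)=\sum_{N\text{ of level }\nu}\Big(\dim(W\cap N)-\frac{\dim N\,\dim W}{\dim V}\Big).
\]
We call the list \emph{stable} if $(\theta_1(W),\theta_2(W),\theta_3(W))$ is lexicographically negative for all $0\neq W\subsetneq V$. We call it \emph{unstable} if this triple is lexicographically positive for some $W$. \hfill$\oslash$
\end{definition}

\noindent Assign levels $\nu_i,\nu'_j$ to the subspaces $V_i,V'_j$ of a configuration. Choose an ample $\QQ$-divisor $A_0=A-\sum_{a>s}c_ae_a$ on $S_0$. Define $H_\epsilon=H_1+H'_2$ by
\[
H_1=(1-\epsilon)A+\epsilon\Big(A_0-\sum_i\epsilon^{\nu_i}C_i\Big),\qquad
H_2=(1-\epsilon)A+\epsilon\Big(A_0-\sum_j\epsilon^{\nu'_j}C_j\Big).
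\]
For small rational $\epsilon>0$, the divisors in the large brackets are ample. So $H_\epsilon$ is ample and satisfies the hypothesis of Theorem \ref{class}.

\begin{proposition}\label{match}
Let $\epsilon$ be sufficiently small in terms of $r$, and let $V$ be a configuration of rank $r$ over any $k$. If $V$ is stable, then $\cE(V)$ is $\mu$-stable with respect to $H_\epsilon$. If $V$ is unstable, then $\cE(V)$ is not $\mu$-semistable.
\end{proposition}
\begin{proof}
We have $\deg C_i=\epsilon^{1+\nu_i}$, $\deg C'_j=\kappa\epsilon^{1+\nu'_j}$ and $\kappa=1+O(\epsilon^4)$. For $0\neq W\subset V$, the sheaf $\cE_W=\cE(V)\cap(W\otimes\cO_X)$ comes from the subspaces $W\cap V_i$, $W\cap V'_j$ of $W$. Hence
\[
\dim W\cdot\big(\mu(\cE_W)-\mu(\cE(V))\big)=\epsilon^2\theta_1(W)+\epsilon^3\theta_2(W)+\epsilon^4\theta_3(W)+O(\epsilon^5).
\]
The numbers $r\theta_\nu(W)$ are integers. They and the implied constant are bounded in terms of $r$. This proves the second assertion. It also proves the required inequality for every subsheaf whose saturation in $V\otimes\cO_X$ has the form $W\otimes\cO_X$.

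Any other nonzero subsheaf $\cG\subset\cE(V)$ defines a nonconstant rational map from $X$ to a Grassmannian of $V$. Its saturation has first Chern class $-M_1-M'_2$, where $M_1,M_2$ are effective and one of them moves. A divisor on $S$ which moves has positive intersection with $A$. So $\deg\cG\leq-(1-\epsilon)\min(1,\kappa)\leq-\frac12$, and $\mu(\cG)\leq-\frac1{2r}<\mu(\cE(V))$ for small $\epsilon$.
\end{proof}

\section{A Universal System of Subspaces}

This section is linear algebra over $\ZZ$. We first show how stability produces a space of polynomials. We then study which operators on this space can be specified by a bounded number of inclusions, and use them to impose arbitrary equations. Open conditions other than stability are not available to us, because the moduli spaces are to be projective.

\subsection{Frames and Kronecker Modules}

Let $b\geq2$. Let $V$ be a vector space of dimension $bu$, with subspaces $F_1,\ldots,F_b$ of dimension $u$ and a subspace $K$ of codimension $u$. We call these a \emph{frame} if $V=\bigoplus F_i$ and each $F_i$ maps isomorphically to $U=V/K$. Then $V=U^b$ canonically, with $K=\{\sum x_i=0\}$, and we call the $F_i$ \emph{blocks}. The same identification holds for subbundles over $B$ which form a frame in every fibre.

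\begin{proposition}\label{frame}
Let $\theta$ be the function of Definition \ref{stab} for a level consisting of $F_1,\ldots,F_b,K$. If these form a frame, then $\theta(W)\leq0$, with equality if and only if $W=W_0^b$ for a subspace $W_0\subset U$. Otherwise $\theta(W)>0$ for some $W$.
\end{proposition}
\begin{proof}
Let $W_0$ be the image of $W$ in $V/K$ and let $w=\sum\dim(W\cap F_i)$. Then
\[
\theta(W)=w-\dim W_0-(1-\tfrac1b)\dim W .
\]
If $W=F_i\cap K$ is nonzero, then $\theta(W)\geq\frac1b\dim W>0$. If $W=\sum F_i$ has codimension $c>0$, then $\theta(W)\geq(1-\frac1b)c>0$. For a frame we have $w\leq\dim W$ and $\dim W_0\geq w/b$. So $\theta(W)\leq0$, and equality holds exactly when $W=W_0^b$.
\end{proof}

A subspace $R\subset U^2$ gives a Kronecker module $R\rightrightarrows U$. We define its slope to be $\dim R/\dim U$. Denote by $P_n$ the module
\begin{equation}\label{std}
U=\ZZ[t]_{\leq n},\qquad R=\{(x,tx)\mid\deg x<n\},
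\end{equation}
as well as its base changes. Over $k$, it is the only indecomposable Kronecker module with dimensions $(n,n+1)$, and it satisfies $\mathrm{End}(P_n)=k$ and $\mathrm{Ext}^1(P_n,P_n)=0$ \cite[Sect.~VIII.7]{ARS}.

\begin{proposition}\label{kron}
Let $\dim U=n+1$ and let $R\subset U^2$ have dimension $n$. For $0\neq W_0\subsetneq U$, the number $\dim(R\cap W_0^2)-\frac n{n+1}\dim W_0$ is nonzero. It is negative for all such $W_0$ if and only if $(R\rightrightarrows U)\cong P_n$. A family of Kronecker modules over $B$ with all geometric fibres isomorphic to $P_n$ is canonically of the form $P_n\otimes L$ for a line bundle $L$.
\end{proposition}
\begin{proof}
The number is not an integer, so it is nonzero. For $P_n$ we have $\dim(R\cap W_0^2)<\dim W_0$, as we see by considering an element of maximal degree, so the number is negative. For a nontrivial direct sum decomposition, the numbers of the two summands add up to zero. This proves the equivalence.

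In a family, $\mathrm{Hom}(P_n,-)$ and $\mathrm{Ext}^1(P_n,-)$ are the kernel and cokernel of a map of vector bundles on $B$, which is surjective in every fibre. Its kernel is a line bundle $L$, and the evaluation map from $P_n\otimes L$ is an isomorphism in every fibre.
\end{proof}

\subsection{Definable Subspaces and Operators}

Let $l\geq1$ be a parameter and $n=6l$. Let $U,R$ be as in \eqref{std}. We work in $U^b$ with its standard frame, and we place $R$ in the first two blocks. The number $b$ is fixed, independently of $l$, and is large enough for the finitely many constructions below.

\begin{definition}
A \emph{problem} consists of finitely many unknown subbundles of $U^b$, their ranks, and a list of inclusions among the unknowns and $F_1,\ldots,F_b,K,R$. The ranks are affine linear functions of $l$, and the remaining data do not depend on $l$. A direct summand of $U^b$, given for every $l$, is \emph{definable} if it is the value of an unknown in a problem which has exactly one solution over every $B$ for every $l$. An operator $U^c\to U^{c'}$ is \emph{definable} if its graph is. \hfill$\oslash$
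\end{definition}

\noindent Suppose that in every solution of a problem, the sum of two subbundles $N,N'$ is a subbundle whose rank is a given affine linear function of $l$. Then we can \emph{adjoin} $N+N'$ or $N\cap N'$ without changing the solutions: we add an unknown of the correct rank which contains both, or is contained in both. We use this in two cases. The first is the transversal case, in which fibrewise $N\cap N'=0$ or $N+N'$ is a given sum of blocks. The second is the case in which $N,N'$ are definable and their intersection has the same dimension over every field.

Transversal sums and intersections give the following operations on an unknown $N$.
\begin{enumerate}
\item[(a)] We can adjoin sums of blocks, their intersections with $K$, and direct sums of unknowns lying in disjoint sets of blocks.
\item[(b)] If the $j$th component of $N$ is zero, then $(N+K\cap(F_i+F_j))\cap\sum_{h\neq i}F_h$ is $N$ with its $i$th component moved to the $j$th block. So we can permute blocks.
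\item[(c)] If forgetting some blocks is fibrewise injective on $N$, then we can adjoin the image. Add the forgotten blocks to $N$ and intersect with the remaining ones.
\item[(d)] If $f\colon U^c\to U^{c'}$ is definable and $N\subset U^c$, then we can adjoin the graph of $f|_N$, by intersecting the graph of $f$ with $N\oplus U^{c'}$. Requiring this graph to lie in $U^c\oplus N'$ imposes the condition $f(N)\subset N'$.
\end{enumerate}
The operators $x\mapsto-x$ and $(x,y)\mapsto-x-y$ are definable by (a). Applying (c) and (d) to graphs, we see that definable operators are closed under composition and under forming pairs. Hence they are closed under sums, differences and forming matrices. By (b), the inverse of a definable automorphism is definable.

Let $\sigma\colon U\to U$ be multiplication by $t$, with $\sigma(t^n)=0$. Let $\delta\colon U\to U$ be division by $t$, with $\delta(1)=0$.

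\begin{proposition}\label{unit}
The lines $\ZZ\cdot1$ and $\ZZ\cdot t^n$ and the operators $\sigma$ and $\delta$ are definable.
\end{proposition}
\begin{proof}
Let $f$ be $t^2-t$ or $t^3-t^2$, and put $e=\deg f$ and $w=n/e$. Intersecting copies of $R$ in consecutive blocks defines $\{(x,tx,\ldots,t^ex)\mid\deg x\leq n-e\}$. By (c) and (d), the submodule $R_f=\{(x,fx)\mid\deg x\leq n-e\}$ is definable. The basis $t^if^j$, $0\leq i<e$, shows that
\[
(R_f\rightrightarrows U)\cong P_w\oplus P_{w-1}^{\oplus(e-1)},
\]
where the first summand has underlying space $N_f=\langle1,f,\ldots,f^w\rangle$.

Introduce an unknown $N\subset U$ of rank $w+1$ and an unknown of rank $w$ contained in both $R_f$ and $N\oplus N$. The solutions are the Kronecker submodules with dimensions $(w,w+1)$. Over $k$, the modules $P_w$ and $P_{w-1}$ are stable by Proposition \ref{kron}, of slopes $\frac w{w+1}>\frac{w-1}w$. A submodule with nonzero image in the second summand therefore has slope less than $\frac w{w+1}$. So $P_w$ is the only solution over $k$. The tangent space at this point is $\mathrm{Hom}(P_w,P_{w-1})^{\oplus(e-1)}=0$. The scheme of solutions is thus unramified over $\ZZ$, and it has a section meeting every point. Such a section is an isomorphism. Hence $N_f$ is definable.

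Over every field, $k[t^2-t]\cap k[t^3-t^2]=k$ (compare \cite{BWZ}). Indeed, suppose $x\neq0$ lies in both rings and $x(0)=0$. As a polynomial in $t^2-t$, it vanishes to the same positive order at $0$ and $1$. As a polynomial in $t^3-t^2$, its order at $0$ is twice its order at $1$. This is absurd. So the intersection $\ZZ\cdot1$ of the two modules $N_f$ is definable.

The symmetry $t^i\mapsto t^{n-i}$ exchanges $R$ with its transpose, so $\ZZ\cdot t^n$ is definable too. The graph of $\sigma$ is $R+\ZZ(t^n,0)$, and the graph of $\delta$ is the sum of the transpose of $R$ and $\ZZ(1,0)$.
\end{proof}

\begin{proposition}\label{rec}
Let $f,u\colon U\to U$ be definable operators with $f^{n+1}=0$. Then the following operators are definable:
\[
\langle f,u\rangle\colon t^j\mapsto f^ju(1),\qquad[u,f]\colon x\mapsto\sum_{j=0}^n(uf^jx)_0\,t^j .
\]
Here $y_j$ denotes the coefficient of $t^j$ in $y$.
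\end{proposition}
\begin{proof}
Let $N\subset U^2$ be an unknown of rank $n+1$. For the first operator, require that $N$ contains $(1,u(1))$ and is preserved by $\sigma\oplus f$. Then $N$ contains all $(t^j,f^ju(1))$, so it contains the graph of $\langle f,u\rangle$.

For the second, note that $1-\sigma\delta$ takes the constant term. Require that $N$ is killed by $(x,y)\mapsto(1-\sigma\delta)(ux-y)$ and preserved by $f\oplus\delta$. Then every $(x,y)\in N$ satisfies $(uf^jx)_0=y_j$, so $N$ is contained in the graph of $[u,f]$.

In both cases $N$ equals the graph, since both are subbundles of the same rank. Conversely, the graphs satisfy the conditions because $f^{n+1}=0$.
\end{proof}

Write $n=\sum n_i2^i$ in binary. For $a=1,\ldots,5$, put $c_a(t)=\sum_jn_{6j+a}t^j$.

\begin{proposition}\label{digits}
The operators $c_a(\delta)$ and $c_a(\sigma)$ are definable. Any five polynomials with coefficients in $\{0,1\}$ occur as $c_1,\ldots,c_5$ for some $l$.
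\end{proposition}
\begin{proof}
We have $(1-\delta\sigma)(1-\sigma)^{-1}(1)=t^n$. So the reflection
\[
\rho=\langle\delta,(1-\delta\sigma)(1-\sigma)^{-1}\rangle\colon t^j\mapsto t^{n-j}
\]
is definable. The operator $h=[1+\delta,\delta^2]\,\sigma\delta$ satisfies $h(1)=0$ and $h(t^i)=t^{\lfloor i/2\rfloor}$ for $i>0$. In particular $h^{n+1}=0$. The operator $\langle h^6,h^a\rho\rangle$ sends $t^j$ to $h^{6j+a}(t^n)$. This is an odd power of $t$ if $n_{6j+a}=1$, and it is an even power or zero otherwise. The constant term of $\delta(1-\delta^2)^{-1}t^i$ is $1$ for odd $i$ and $0$ for even $i$. Therefore
\[
c_a(\delta)=\big[\,\delta(1-\delta^2)^{-1}\langle h^6,h^a\rho\rangle,\ \delta\,\big],\qquad c_a(\sigma)=\rho\,c_a(\delta)\,\rho .
\]

The five polynomials prescribe the digits $n_i$ with $6\nmid i$. Of the remaining digits, take $n_{18}=1$, choose $n_6,n_{12}$ such that $3\mid n$, and set all others to zero. This is possible because $2^6\equiv1\pmod3$. Then $n$ is a positive multiple of $6$.
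\end{proof}

\subsection{Moduli Spaces of Systems of Subspaces}

\begin{theorem}\label{univ}
There exist a finite set $I$ with levels in $\{2,3,4\}$, a set $\mathcal{A}$ of ordered pairs of distinct elements of $I$, a further such pair $(i_0,j_0)$, and affine linear functions $d,d_i$ of $l$, with the following properties. By a \emph{solution} over $B$ we mean a vector bundle $\cV$ of rank $d$ with subbundles $\cV_i$ of rank $d_i$, $i\in I$, such that $\cV_i\subset\cV_j$ for all $(i,j)\in\mathcal{A}$.
\begin{enumerate}
\item[$\mathrm{(i)}$] For every $l\geq1$, every solution over $k$ is either stable or unstable.
\item[$\mathrm{(ii)}$] Let $\overline Y$ be projective over $\ZZ$ and let $Y\subset\overline Y$ be open. Then for some $l$ there is a solution over $\overline Y$ with stable fibres such that every solution with stable fibres over any $B$ is, up to twisting by a line bundle, its pull-back along a unique morphism $B\to\overline Y$. Moreover, $Y$ is the locus where the fibres of $\cV_{i_0}$ and $\cV_{j_0}$ intersect trivially.
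\end{enumerate}
\end{theorem}
\begin{proof}
\emph{The system.} For $a=1,2,3$, put $\sigma_a=\sigma c_a(\sigma)$, $\delta_a=\delta c_a(\delta)$ and $\pi_a=1-\sigma_a\delta_a$. For $a=4,5$, put
\[
Q_a=\big[\,c_a(\delta)(1+\sigma_3)^{-1}\pi_3,\ \sigma_2\,\big].
\]
These operators are definable by Propositions \ref{rec} and \ref{digits}. To the problems defining them, add an unknown $\Lambda\subset U^2$ of rank $n+1$ and an unknown $\lambda\subset U$ of rank $1$. Using (d), impose the following conditions:
\begin{enumerate}
\item[(1)] $\Lambda$ contains the image of $x\mapsto(0,\sigma_1x)$ and is killed by $(1-\pi_2)\oplus\pi_1$;
\item[(2)] $\Lambda$ is preserved by $\delta_1\oplus0$ and by $\pi_2\sigma_1\oplus0$;
\item[(3)] $\lambda\oplus0\subset\Lambda$ and $Q_4(\lambda)=0$.
\end{enumerate}
Finally, adjoin the graph of $Q_5|_\lambda$ in the first two blocks. In the resulting problem, all unknowns are uniquely determined by $\Lambda$ and $\lambda$.

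Let $I$ index these unknowns together with $F_1,\ldots,F_b,K,R$, and let $d=b(n+1)$. Let $\mathcal{A}$ be the list of all inclusions, where we include the unknown $F_1+F_2$ and the inclusion of $R$ in it. Let $i_0$ index the graph of $Q_5|_\lambda$ and let $j_0$ index $F_1$. We give $F_1,\ldots,F_b,K$ level $2$, we give $R$ level $3$, and we give all others level $4$.

\medskip\noindent\emph{Stability.} Consider a solution over $k$. By Proposition \ref{frame}, it is unstable unless the subspaces of level $2$ form a frame. If they do, then $\theta_2\leq0$, with equality exactly on the subspaces $W_0^b$. On those, $\theta_3$ is the number in Proposition \ref{kron}. So the solution is stable if $(R\rightrightarrows U)\cong P_n$ and unstable otherwise. This proves (i).

By the last part of Proposition \ref{kron}, a solution over $B$ with stable fibres is canonically the twist by a line bundle of one in which $F_1,\ldots,F_b,K,R$ are standard. So such solutions, up to isomorphism and twisting, correspond bijectively to pairs $(\Lambda,\lambda)$ over $B$ satisfying (1)--(3).

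\medskip\noindent\emph{The choice of $l$.} After a Veronese embedding, $\overline Y\subset\PP^{m-1}_\ZZ$ is cut out by quadrics as a scheme, and $\overline Y\setminus Y$ is cut out by quadrics as a set. Embed $\PP^{m-1}$ diagonally in $\PP^{m-1}\times\PP^{m-1}$. Then $\overline Y$ is the zero scheme of a list of bilinear forms, and $\overline Y\setminus Y$ is the zero set on $\overline Y$ of a second list. We may assume that both lists have the same length $M\geq1$. Put $D=m^2M$.

Identify $\ZZ^m\otimes\ZZ^m$ with $\ZZ[t]_{<m^2}$, the basis vector with indices $0\leq i,j<m$ corresponding to $t^{i+mj}$. Number the forms in the first list by $0\leq j<M$, and let $\gamma_{m^2j+i}\in\ZZ$ be the value of the $j$th form on $t^i$. Choose a polynomial $c_4=\sum c_{4,i}t^i$ with coefficients in $\{0,1\}$ such that
\[
\sum_{u\geq0}(-1)^uc_{4,i+Du}=\gamma_i\qquad(0\leq i<D).
\]
Choose $c_5$ in the same way for the second list. Put $c_1=t^{m-1}$, $c_2=t^{m^2-1}$ and $c_3=t^{D-1}$, and take $l$ from Proposition \ref{digits}. Note that $n$ exceeds $D$ and the degrees of all $c_a$.

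Now $\sigma_1,\sigma_2,\sigma_3$ are $\sigma^m,\sigma^{m^2},\sigma^D$, and $\pi_1,\pi_2,\pi_3$ are the truncations to degrees less than $m,m^2,D$. The constant term of $c_4(\delta)(1+\sigma^D)^{-1}\pi_3t^i$ is $\gamma_i$ for $i<D$ and zero for $i\geq D$. Hence, for $x\in\ZZ^m\otimes\ZZ^m$, the coefficients of $Q_4x$ are the values on $x$ of the forms in the first list, followed by zeros. The same holds for $Q_5$ and the second list.

Condition (1) says that $\Lambda=\Lambda_0\oplus\sigma^mU$ for a subbundle $\Lambda_0\subset\cO_B^m\otimes\cO_B^m$ of rank $m$. The operators $\delta^m$ and $\pi_2\sigma^m$ act as the two shifts on the second tensor factor, and these generate the ring of all integer $m\times m$ matrices. So (2) says that $\Lambda_0=L_1\otimes\cO_B^m$ for a line subbundle $L_1\subset\cO_B^m$. Condition (3) says that $\lambda=L_1\otimes L_2$ for a second line subbundle $L_2$, and that $(L_1,L_2)$ is a $B$-point of $\overline Y$. Finally, the graph of $Q_5|_\lambda$ meets $F_1$ trivially exactly where $Q_5(\lambda)\neq0$, that is, over $Y$.
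\end{proof}

\section{Moduli Spaces of Sheaves on a Toric Fourfold}

In this section, we combine the previous two. One obstacle remains. The Chern character of $\cE(V)$ records $\dim(V_i\cap V'_j)$ for \emph{all} $i,j$, whereas the intersections of the subspaces in Theorem \ref{univ} may jump along $Y$. We remove it by giving each subspace a block of its own.

\subsection{Separating the Subspaces}

Take the data of Theorem \ref{univ}. Let $\mathcal{A}^+$ be $\mathcal{A}$ together with $(i_0,j_0)$. Put $d_a=d_i$ for $a=(i,j)\in\mathcal{A}$, and $d_a=0$ for $a=(i_0,j_0)$. In a vector space $V^+$ of dimension $r=|I|\,d$, we consider two lists of subspaces.
\begin{itemize}
\item The first list consists of subspaces $E_i$ of dimension $d_i$, for $i\in I$, and a subspace $K^+$ of codimension $d$.
\item The second list consists of subspaces $F^+_i$ of dimension $d$, for $i\in I$, and subspaces $N_a$ of dimension $d_i+d_j$, for $a=(i,j)\in\mathcal{A}^+$.
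\end{itemize}
We prescribe the intersections between the two lists as follows:
\begin{equation}\label{dims}
\begin{aligned}
\dim(E_i\cap F^+_j)&=\begin{cases}d_i&\text{if }i=j\\0&\text{otherwise,}\end{cases}
&\qquad\dim(E_i\cap N_a)&=\begin{cases}d_i&\text{if }i\in a\\0&\text{otherwise,}\end{cases}\\
\dim(K^+\cap F^+_j)&=0,&\dim(K^+\cap N_a)&=d_a .
\end{aligned}
\end{equation}
Pad the shorter list with copies of $V^+$, and let $s$ be the common length. This defines a type $q(l)$ which is affine linear in $l$, so that
\[
v(q(l))=v_0+lv_1 .
\]
We give $K^+$ and the $F^+_i$ level $1$, we give $E_i$ the level of $i$, and we give all others level $4$. The number $s$ and the levels do not depend on $l$. They determine $X$ and $H_\epsilon$ as in section 2.

\begin{proposition}\label{sep}
\begin{enumerate}
\item[$\mathrm{(i)}$] Consider two such lists over $k$ whose intersections have dimensions at least those in \eqref{dims}. Then they are stable or unstable. If they are stable, they come from a stable solution in the sense of Theorem \ref{univ}, and they have type $q(l)$ if and only if $V_{i_0}\cap V_{j_0}=0$.
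\item[$\mathrm{(ii)}$] Configurations of type $q(l)$ over $B$ with stable fibres are equivalent to solutions over $B$ whose fibres are stable and satisfy $V_{i_0}\cap V_{j_0}=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) If $K^+$ and the $F^+_i$ do not form a frame, the lists are unstable by Proposition \ref{frame}. Otherwise $V^+=V^I$ with $V=V^+/K^+$. The inequalities give $E_i\subset F^+_i$, so $E_i$ is a subspace $V_i\subset V$ placed in the $i$th block. They also give $N_a=E_i\oplus E_j$ for $a=(i,j)$. Then $K^+\cap N_a\cong V_i\cap V_j$, so $V_i\subset V_j$ for $(i,j)\in\mathcal{A}$. All equalities in \eqref{dims} now hold, except possibly the last one for $a=(i_0,j_0)$.

We have $\theta_1\leq0$, with equality exactly on the subspaces $W^I$ for $W\subset V$. On $W^I$, the functions $\theta_2,\theta_3$ agree with those of the solution $(V,V_i)$ on $W$. The claim follows from Theorem \ref{univ}(i).

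(ii) The same construction works over $B$. We only need to observe that, for subbundles $N,N'$ of a vector bundle $\cV$, the sheaf $\cV/(N+N')$ is locally free of the same rank as $\cV/N'$ if and only if $N\subset N'$. This gives $E_i\subset F^+_i$ and $N_a=E_i\oplus E_j$. Since
\[
\cV^+/(K^+ +N_a)=\cV/(\cV_i+\cV_j),
\]
it also gives the inclusions in $\mathcal{A}$.

Conversely, start with a solution as in (ii) and put $\cV^+=\cV^I$. The sums $E_i+F^+_j$ and $E_i+N_a$ are direct sums of subbundles of blocks, and $K^++F^+_j=\cV^+$. The displayed quotient is locally free of the required rank, because either $\cV_i\subset\cV_j$ or the two subbundles meet trivially in every fibre. So we obtain a configuration of type $q(l)$.
\end{proof}

\subsection{The Moduli Spaces and Their Fixed Point Loci}

As usual, the moduli functors parametrise flat families up to isomorphism and twisting by line bundles on the base \cite[Sect.~4.1]{HL}.

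\begin{theorem}[Theorem \ref{intro}]\label{main}
Let $\overline Y$ be projective over $\ZZ$ and let $Y\subset\overline Y$ be open. Choose $l$ as in Theorem \ref{univ} and put $v=v_0+lv_1$. For all sufficiently small rational $\epsilon>0$, the scheme $Y$ represents the moduli functor of $\mu$-stable vector bundles on $(X,H_\epsilon)$ with Chern character $v$, and $T$ acts trivially on it. If $Y=\overline Y$, then every $\mu$-semistable torsion free sheaf with Chern character $v$ is a $\mu$-stable vector bundle, and
\[
Y\cong\cM^{ss}_{H_\epsilon}(v)=\cM^s_{H_\epsilon}(v)=\cM^s_{H_\epsilon}(v)^T .
\]
\end{theorem}
\begin{proof}
Choose $\epsilon$ such that Theorem \ref{class} and Proposition \ref{match} apply. Let $\cE$ be a $\mu$-semistable torsion free sheaf over $k$ with Chern character $v$. By Theorem \ref{class}, we have $\cE^{\vee\vee}\cong\cE(V^+)$ for lists as in Proposition \ref{sep}(i). These lists are not unstable by Proposition \ref{match}, so they are stable. Hence $\cE^{\vee\vee}$ is $\mu$-stable and determines a point $y\in\overline Y(k)$.

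The quotient $\cE^{\vee\vee}/\cE$ vanishes if and only if its Chern character does. By Proposition \ref{sep}(i), this happens exactly when $V^+$ has type $q(l)$, that is, when $y\in Y$. Conversely, every stable configuration of type $q(l)$ gives a $\mu$-stable vector bundle with Chern character $v$, by Proposition \ref{match}.

So the $\mu$-stable vector bundles with Chern character $v$ are exactly those which come from stable configurations of type $q(l)$. Proposition \ref{fam} extends this to families. By Proposition \ref{sep}(ii) and Theorem \ref{univ}(ii), their moduli functor is represented by $Y$. The universal family has the form $\cE(\cV^+)$, so it is equivariant for the action of $T$ on the first factor of $X\times Y$. The action morphism $T\times Y\to Y$ and the projection therefore classify the same family, and they coincide.

If $Y=\overline Y$, then $y\in Y$ always holds, so every $\cE$ as above is a $\mu$-stable vector bundle. Since $\mu$-stability implies Gieseker stability and Gieseker semistability implies $\mu$-semistability, the moduli functors in the statement are all equal.
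\end{proof}

\noindent The first paragraph of the proof applies to every $l\geq1$. It shows that the $\mu$-semistable sheaves with Chern character $v_0+lv_1$ are the torsion free sheaves with this Chern character whose reflexive hull comes from stable lists. Hence $\cM^{ss}_{H_\epsilon}(v_0+lv_1)$ does not depend on $\epsilon$ once $\epsilon$ is small. We denote it by $\cM_l$.

\begin{example}\label{exchar}
Let $p$ be a prime and $Y=\mathrm{Spec}(\mathbb{F}_p)$. Then $v_0+lv_1$ is the Chern character of a unique stable vector bundle on $X$ in characteristic $p$. In every other characteristic, it is not the Chern character of any semistable sheaf. So the set of $l$ for which $\cM_l$ has a $k$-point determines the characteristic of $k$. For $Y=\mathrm{Spec}(\ZZ/p^j)$, we get a stable vector bundle which lifts modulo $p^j$ and no further. \hfill$\oslash$
\end{example}

\begin{example}\label{exhard}
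Let $\mathcal{J}$ be a collection of subsets of $\{1,\ldots,m-1\}$. Define $Y\subset\PP^{m-1}$ by
\[
x_i^2=x_0x_i\quad(0<i<m),\qquad x_0\sum_{i\in J}x_i=x_0^2\quad(J\in\mathcal{J}).
\]
The points of $Y(\mathbb{C})$ are the subsets which meet every $J\in\mathcal{J}$ exactly once. Deciding whether there is one is the exact cover problem, which is NP-complete \cite{Kar}. Counting them includes counting perfect matchings in bipartite graphs, which is $\#\mathrm{P}$-complete \cite{Val}. All coefficients are $0$ or $\pm1$, so the proof of Theorem \ref{univ} produces the binary expansion of $l$ in polynomial time. Therefore, with $l$ given in binary, deciding whether $\cM_l(\mathbb{C})$ is nonempty is NP-hard. Computing the $l$th coefficient of the generating function of Euler characteristics
\[
\sum_{l\geq1}e(\cM_l(\mathbb{C}))\,z^l
\]
is $\#\mathrm{P}$-hard. \hfill$\oslash$
\end{example}

\begin{thebibliography}{BWZ}
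\bibitem[ARS]{ARS} M.~Auslander, I.~Reiten, S.~Smal{\o}, \emph{Representation Theory of Artin Algebras}, Cambridge University Press, 1995.
\bibitem[BWZ]{BWZ} R.~Beals, J.~Wetherell, M.~Zieve, \emph{Polynomials with a common composite}, Israel J.~Math.~174 (2009).
\bibitem[DLP]{DLP} J.-M.~Dr\'ezet, J.~Le Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$}, Ann.~Sci.~\'Ecole Norm.~Sup.~18 (1985).
\bibitem[FMS]{FMS} H.~Fu, C.~Miller, W.~Slofstra, \emph{The membership problem for constant-sized quantum correlations is undecidable}, arXiv:2101.11087.
\bibitem[Har]{Har} R.~Hartshorne, \emph{Stable reflexive sheaves}, Math.~Ann.~254 (1980).
\bibitem[Hil]{Hil} L.~Hille, \emph{Tilting line bundles and moduli of thin sincere representations of quivers}, An.~\c{S}tiin\c{t}.~Univ.~Ovidius Constan\c{t}a Ser.~Mat.~4 (1996).
\bibitem[HL]{HL} D.~Huybrechts, M.~Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge University Press, 2010.
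\bibitem[Kar]{Kar} R.~Karp, \emph{Reducibility among combinatorial problems}, in: Complexity of Computer Computations, Plenum, 1972.
\bibitem[Kly]{Kly} A.~Klyachko, \emph{Equivariant bundles on toral varieties}, Math.~USSR-Izv.~35 (1990).
\bibitem[Koo1]{Koo1} M.~Kool, \emph{Fixed point loci of moduli spaces of sheaves on toric varieties}, arXiv:0810.0418.
\bibitem[Koo2]{Koo2} M.~Kool, \emph{Euler characteristics of moduli spaces of torsion free sheaves on toric surfaces}, arXiv:0906.3393.
\bibitem[KPY]{KPY} L.~K\"uhne, R.~Pendavingh, G.~Yashfe, \emph{Von Staudt constructions for skew-linear and multilinear matroids}, arXiv:2012.07361.
\bibitem[Lan]{Lan} A.~Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math.~J.~124 (2004).
\bibitem[Nod]{Nod} B.~I.~U.~N{\o}dland, \emph{Murphy's law for toric vector bundles on smooth projective toric varieties}, arXiv:2002.00609.
\bibitem[Pay]{Pay} S.~Payne, \emph{Moduli of toric vector bundles}, arXiv:0705.0410.
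\bibitem[Rei]{Rei} M.~Reineke, \emph{Every projective variety is a quiver Grassmannian}, Algebr.~Represent.~Theory 16 (2013).
\bibitem[Rin]{Rin} C.~M.~Ringel, \emph{Quiver Grassmannians for wild acyclic quivers}, Proc.~Amer.~Math.~Soc.~146 (2018).
\bibitem[Sch]{Sch} R.~F.~Schmiermann, \emph{Murphy's law on a fixed locus of the Quot scheme}, arXiv:2307.16272.
\bibitem[Vak]{Vak} R.~Vakil, \emph{Murphy's Law in algebraic geometry: badly-behaved deformation spaces}, Invent.~Math.~164 (2006).
\bibitem[Val]{Val} L.~Valiant, \emph{The complexity of computing the permanent}, Theoret.~Comput.~Sci.~8 (1979).
\end{thebibliography}

\end{document}
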